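\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\qedsymbol}{$\diamondsuit$}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Hereditary synthesis and the dichotomy conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every non-discrete locally compact abelian group contains a compact set $E$ which is not a Helson set, although every function with a H\"older continuous derivative operates on the restriction algebra $A(E)$. This disproves Katznelson's dichotomy conjecture, in particular on the circle. The norm of $e^{if}$ in $A(E)$ grows at most linearly with the norm of the real function $f$, which is the slowest rate possible for a non-Helson set. Moreover, every closed subset of $E$ satisfies spectral synthesis, and $E$ is not a countable union of Helson sets. On a compact metrizable group, every w*-closed masa-bimodule generated by convolution operators supported in $E$ is therefore reflexive and is spanned by normalizing bimodules.
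\end{abstract}

\maketitle

\section{Introduction and preliminaries}

This paper concerns the question of how thin a set has to be if all of its closed subsets are to satisfy spectral synthesis, and the closely related question of which functions operate on its restriction algebra.

Katavolos and Todorov \cite{kt} proved that a w*-closed normalizing masa-bimodule $\mathcal U$ is synthetic in the sense of Arveson \cite{a}, and that its w*-closed sub-bimodules inherit this property when they are modules over $\mathcal U^*\mathcal U$. On an abelian group, each translation generates a normalizing masa-bimodule. For the span of these bimodules over a closed set $E$, the work of Froelich \cite{fr} turns hereditary synthesis for translation invariant submodules into a classical condition: $E$ must be a set of \emph{spectral resolution}, meaning that each of its closed subsets is a set of synthesis. Malliavin showed that a non-discrete group never has this property \cite{m1}, and that a set of resolution on the circle is a set of uniqueness \cite{m2}. Countable compact sets and Kronecker sets are sets of resolution, the latter by a theorem of Varopoulos (see \cite{gm,kah}). The examples known to us are all countable unions of Helson sets. A Helson set may, on the other hand, fail synthesis \cite{ko}.

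Malliavin's theorem depends on the behaviour of exponentials $e^{if}$ in the Fourier algebra. So does Katznelson's theorem \cite{k1} that only analytic functions operate on $A(\T)$. At the opposite extreme, every continuous function operates on the restriction algebra $A(E)$ of a Helson set. The \emph{dichotomy conjecture}, which goes back to Katznelson, asserts that nothing lies in between: either the compact set $E$ is a Helson set, or only analytic functions operate on $A(E)$. The books \cite{gm,kah} discuss the conjecture and the classes of sets for which it is known, such as those containing arbitrarily long arithmetic progressions. It was verified for a class of random sets by Katznelson and Malliavin \cite{km}, and its analogue for tensor algebras was proved by Bourgain \cite{b}. Zafran \cite{z} and Pisier \cite{p} showed that the analogue for homogeneous Banach algebras is false. Their constructions do not yield restriction algebras.

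We show that the conjecture fails in every non-discrete locally compact abelian group (Theorem \ref{main}). We construct a compact set $E$, carrying a probability measure which vanishes on all Helson sets, such that
\[
\|e^{if}\|_{A(E)}\le C\,(1+\|f\|_{A(E)})\qquad\text{for all real } f\in A(E).
\]
No slower rate is possible (Lemma \ref{lower}). All functions of class $C^{1,\alpha}$, $\alpha>0$, operate on $A(E)$, and $E$ is a set of spectral resolution.

These properties of $A(E)$ have a common source: near $E$, each polynomial in $k$ characters, bounded by one and of controlled degree, agrees with a function of norm $O(\sqrt k)$. We force this, one polynomial at a time, by means of a Riesz product whose coefficients are the polynomial multiplied by a constant of order $k^{-1/2}$. The characters introduced at one stage become arguments of the polynomials at later stages, and the difficulty is to prove that this feedback does not produce a Helson set. For this we adapt an idea of Evans and Schulman \cite{es}: information dies out in a circuit whose gates have $k$ inputs and whose outputs have bias below a constant times $k^{-1/2}$. Lemma \ref{noise} is an $L^2$ form of their strong data processing inequality; see also \cite{pw}. The use of Riesz products and the law of large numbers to build thin sets is classical \cite{gm,kah}.

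\bigskip

We now fix notation, referring to \cite{rs,ru} for background. Let $G$ be a locally compact abelian group. Its dual $\Gamma$ is written multiplicatively, and $A(G)$ is the Fourier algebra, with norm $\|\cdot\|$. For a measure or an integrable function $\nu$ we put $\|\nu\|_{PM}=\sup_{\Gamma}|\hat\nu|$. Thus $\|f\nu\|_{PM}\le\|f\|\,\|\nu\|_{PM}$.

For compact $E\subseteq G$, let $I(E)$ be the ideal of functions vanishing on $E$, and $J(E)$ the closure of the ideal of functions vanishing near $E$. The set $E$ satisfies \textbf{synthesis} if $I(E)=J(E)$. We write $\|\cdot\|_E$ for the norm of $A(E)=A(G)/I(E)$, and $\|\cdot\|_{(E)}$ for the larger norm of $A(G)/J(E)$. We call $E$ a \textbf{Helson set} if $A(E)=C(E)$, or equivalently if the total variation of measures on $E$ is bounded by a multiple of their $PM$ norm. A function $\Phi:\R\to\mathbb C$ \textbf{operates} on $A(E)$ if $\Phi\circ f\in A(E)$ for every real $f\in A(E)$. Finally,
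\[
N_E(R)=\sup\{\|e^{if}\|_E : f\in A(E)\text{ real},\ \|f\|_E\le R\}.
\]

The following observation is a form of the idempotent argument in \cite{k2}.

\begin{lemma}\label{lower}
If $E$ is not a Helson set, then $N_E(R)\ge R$ for all $R>0$.
\end{lemma}

\begin{proof}
For disjoint compact sets $K_\pm\subseteq E$, let $\lambda$ be the infimum of the norms of the real $f\in A(E)$ which equal $\pm1$ on $K_\pm$. If these numbers were bounded, then approximating the Hahn decomposition of a real measure by compact sets would show that $E$ is a Helson set. So $\lambda$ can be arbitrarily large. Take such an $f$ of norm at most $\lambda+1$ and put $t=R/(\lambda+1)$. The function $\sin(tf)/\sin t$ also equals $\pm1$ on $K_\pm$, whence $N_E(R)\ge\lambda\sin t$. Now let $\lambda\to\infty$.
\end{proof}

\section{Small corrections of measures}

Until the proof of Theorem \ref{main}, $G$ is a compact metrizable abelian group of one of the following two kinds.

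\smallskip
\noindent\textbf{(I)} The dual $\Gamma$ does not have bounded exponent. We put $S=\T$ and call every nonzero integer \emph{admissible}.

\noindent\textbf{(II)} $G=(\Z/p\Z)^{\mathbb N}$ for a prime $p$. We let $S$ be the group of $p$th roots of unity and call an integer \emph{admissible} if $p$ does not divide it.
\smallskip

In both cases characters take values in $S$, and $\gamma^s=1$ whenever $s$ is not admissible. Unless another measure is indicated, integrals are taken with respect to normalized Haar measure. A \emph{polynomial} is a trigonometric polynomial, and its \emph{spectrum} is the support of its Fourier transform. A \emph{density} is a nonnegative function of integral one.

For each finite $\Lambda\subseteq\Gamma$ and each $M\in\mathbb N$ there is a character $\gamma$ such that
\begin{equation}\label{fresh}
\gamma^s\notin\Lambda\quad\text{for all admissible $s$ with }|s|\le M.
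\end{equation}
In case (I), the characters violating this lie in finitely many cosets of $\{\gamma:\gamma^{M!}=1\}$, which has infinite index. In case (II), take $\gamma$ outside the finite group generated by $\Lambda$.

Put $H=S^{\mathbb N}$, and note that $H\cong H^r$ for every $r$. We write $\Lambda^r$ for the set of products of $r$ elements of $\Lambda$.

\begin{lemma}\label{copies}
There are continuous homomorphisms $\pi_l:G\to H$ such that, for every $w\in C(G\times H)$, the functions $w_l(t)=w(t,\pi_l(t))$ satisfy
\[
\int w_l\to\int w,\qquad \|w_l\|_{PM}\to\|w\|_{PM}.
\]
\end{lemma}

\begin{proof}
Let the finite sets $\Gamma_l$ increase to $\Gamma$. Using \eqref{fresh} repeatedly, choose $\gamma_1,\dots,\gamma_l$ so that $\gamma_1^{s_1}\cdots\gamma_l^{s_l}\notin\Gamma_l$ whenever all $|s_i|\le l$ and some $s_i$ is admissible. Put $\pi_l=(\gamma_1,\dots,\gamma_l,1,1,\dots)$. For each nontrivial character $\sigma$ of $H$, the sequence $\sigma\circ\pi_l$ eventually leaves every finite set. Distinct characters $(\chi,\sigma)$ of $G\times H$ therefore give distinct characters $\chi\cdot(\sigma\circ\pi_l)$ of $G$ for large $l$. This proves the lemma for polynomials $w$, and uniform approximation gives the rest.
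\end{proof}

\begin{lemma}\label{flat}
Let $\varepsilon>0$.

\textbf{(i)} There is a real polynomial $g$ on $G$ with $|g|\le1$, $\int(1-g^2)<\varepsilon$ and $\|g\|_{PM}<\varepsilon$.

\textbf{(ii)} There are continuous densities $r_+,r_-$ on $H$, with disjoint supports, such that $\|r_\pm-1\|_{PM}<\varepsilon$.
\end{lemma}

\begin{proof}
Take a Borel function $q_0:H\to\{\pm1\}$ whose integral is not $0$ or $\pm1$. By Parseval's identity, $\|q_0\|_{PM}<1$. Its tensor powers on $H^r\cong H$ are functions $q:H\to\{\pm1\}$ of arbitrarily small $PM$ norm. For (i), convolve $q$ with a Fej\'er kernel and compose with $\pi_l$ for large $l$. For (ii), approximate $1+q$ and $1-q$ in $L^1$ by nonnegative continuous functions with disjoint supports, and normalize.
\end{proof}

\begin{lemma}\label{step}
For $e\in A(G)$ and $\varepsilon>0$ there is $e_1\in A(G)$, locally constant on an open set of Haar measure greater than $1-\varepsilon$, with $\|e-e_1\|<\varepsilon$.
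\end{lemma}

\begin{proof}
The functions $e$ having this property for every $\varepsilon$ form a closed subalgebra of $A(G)$, which contains the characters of finite order. Let $\chi$ have infinite order. Choose a real $\theta\in A(\T)$ with $\exp(i\theta(z))=z$ outside a closed arc $T$ of measure less than $\varepsilon$. The functions $\chi\exp(-i\theta(\chi^N)/N)$ tend to $\chi$ in $A(G)$. The $N$th of them takes its values in the $N$th roots of unity on the open set $\{\chi^N\notin T\}$, which has measure greater than $1-\varepsilon$. Hence the subalgebra contains every character.
\end{proof}

The next proposition turns an error which is small in mean square into one which is small in $A(G)$. It is essential that $\delta$ depends on $\tau$ only.

\begin{proposition}\label{correct}
For each $\tau\in(0,1)$ there is $\delta>0$ with the following property. Let $\rho$ be a polynomial density on $G$ and let $e\in A(G)$ satisfy $\int|e|^2\rho<\delta$. Then there are a polynomial density $\rho'$, an open set $U$ and a function $e'\in A(G)$ such that
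\[
\|\rho'-\rho\|_{PM}<\tau,\qquad \int_U\rho'>1-\tau,\qquad e'=e\text{ on }U,\qquad\|e'\|<\tau .
\]
\end{proposition}

\begin{proof}
Take $r_\pm$ from Lemma \ref{flat} with $\varepsilon=\tau/4$, and $\psi\in A(H)$ equal to $\pm1$ near the support of $r_\pm$. Put $a=\tau/(4\|\psi\|)$ and $\delta=a^2\tau/32$.

The set $\{|e|\ge a/2\}$ has $\rho$-measure less than $\tau/8$. By Lemma \ref{step} there are a compact set $K$ with $\int_K\rho>1-\tau/8$ and a function $e_1\in A(G)$ with $\|e-e_1\|<\tau/4$, such that $e_1$ is locally constant near $K$ and $|e_1|<a$ on $K$. Thus $K$ is covered by finitely many open sets $V_j$, with disjoint closures, on which $e_1$ takes constant values $c_j$ with $|c_j|<a$. Fix functions in $A(G)$ equal to $1$ on one of the $V_j$ and to $0$ on the others. Adding small multiples of them to $e_1$, we may assume that $\|e-e_1\|<\tau/2$ and that, for some $n$,
\[
c_j=a\sum_{k=1}^n2^{-k}(\epsilon_{jk}+i\epsilon'_{jk}),\qquad \epsilon_{jk},\epsilon'_{jk}\in\{\pm1\}.
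\]
Cutting off and normalizing $\rho$, we obtain a continuous density $\rho_0$, supported in $\bigcup V_j$, with $\|\rho_0-\rho\|_1<\tau/4$.

On $H^{2n}\cong H$, with coordinates $v=(v_1,v_1',\dots,v_n,v_n')$, define
\[
R_j(v)=\prod_{k=1}^n r_{\epsilon_{jk}}(v_k)\,r_{\epsilon'_{jk}}(v_k'),\qquad
\Psi(v)=a\sum_{k=1}^n2^{-k}\big(\psi(v_k)+i\psi(v_k')\big).
\]
Each $R_j$ is a density with $\|R_j-1\|_{PM}<\tau/4$. Also $\|\Psi\|\le\tau/2$, and $\Psi=c_j$ on an open neighbourhood $O_j$ of the support of $R_j$. The function
\[
w(t,v)=\sum_j\rho_0(t)1_{V_j}(t)R_j(v)
\]
is a continuous density on $G\times H$, and $\|w-\rho_0\otimes1\|_{PM}\le\tau/4$. By Lemma \ref{copies}, for large $l$ the density $\tilde\rho=w_l/\int w_l$ satisfies $\|\tilde\rho-\rho\|_{PM}<\tau$. It vanishes outside the open set $U=\bigcup_j\big(V_j\cap\pi_l^{-1}(O_j)\big)$, on which $e_1=\Psi\circ\pi_l$. Put $e'=e-e_1+\Psi\circ\pi_l$, and let $\rho'$ be a polynomial density sufficiently close to $\tilde\rho$ in $L^1$.
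\end{proof}

\section{Riesz products with variable coefficients}

For $k\ge1$, let $\cG_k$ be the set of functions $h(\theta_1,\dots,\theta_k)$ on $G$, where $\theta_1,\dots,\theta_k\in\Gamma$ and $h$ is a real polynomial on $\T^k$, of degree at most $k^2$ in each variable, with $|h|\le1$. For fixed $k$ these polynomials $h$ form a compact subset of $C(\T^k)$. Put
\[
b_k=\frac1{2\sqrt{k+1}}.
\]

\begin{definition}\label{chain}
A \textbf{chain} consists of polynomial densities $\rho_0,\rho_1,\dots$, finite symmetric sets $\{1\}\subseteq\Lambda_1\subseteq\Lambda_2\subseteq\dots\subseteq\Gamma$, and polynomials $g_n$ with $|g_n|\le1$, defined for infinitely many $n\ge0$. We require $\Lambda_j$ to contain the spectra of $\rho_{j-1}$ and of the $g_n$ with $n<j$. Each $j\ge1$ is of one of two kinds.

\textbf{(a)} At a \textbf{Riesz index},
\[
\rho_j=\rho_{j-1}\,(1+b_k\,u\re\gamma_j),
\]
where $k$ and $u=h(\theta_1,\dots,\theta_k)\in\cG_k$ may depend on $j$. The set $\Lambda_j$ contains $\theta_1,\dots,\theta_k$ and the spectrum of $u$. The character $\gamma_j$ belongs to $\Lambda_{j+1}$, and $\gamma_j^s\notin\Lambda_j^{j+4}$ for all admissible $s$ with $|s|\le j+4$.

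\textbf{(b)} At a \textbf{correction index}, $\|\varphi(\rho_j-\rho_{j-1})\|_{PM}\le\varepsilon_j$ for $\varphi=1$ and for $\varphi=g_n$, $n<j$. The sum of the numbers $\varepsilon_j$ is finite.
\end{definition}

At a Riesz index we have
\begin{equation}\label{keep}
\int\varphi\rho_j=\int\varphi\rho_{j-1}\quad\text{if the spectrum of $\varphi$ lies in }\Lambda_j^2.
\end{equation}

We will show that if $g_n$ is almost orthogonal to all characters at time $n$, it remains so at all later times. The following lemma estimates the effect of one factor.

\begin{lemma}\label{noise}
Let $(\Omega,P_0)$ be a probability space, $\mathcal X$ a sub-$\sigma$-algebra, $g\in L^2(P_0)$ and $g_1=\Ex_0[g|\mathcal X]$. Let $q$ be a real measurable function on $\Omega\times S$ with $|q-1|\le b\le 1/2$ and $\int_Sq(\cdot,w)\,dw=1$. Then, for the probability measure $q\,dP_0\,dw$,
\[
\|\Ex[g|\mathcal X,w]\|_2^2\le(1-2b^2)\|g_1\|_2^2+2b^2\|g\|_2^2 .
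\]
\end{lemma}

\begin{proof}
The new measure has marginal $P_0$ on $\Omega$. Put $g_2=g-g_1$. Then $\Ex[g|\mathcal X,w]$ is the orthogonal sum of $g_1$ and
\[
\Ex[g_2|\mathcal X,w]=\frac{\Ex_0[g_2\,(q(\cdot,w)-1)\,|\,\mathcal X]}{\Ex_0[q(\cdot,w)\,|\,\mathcal X]}.
\]
The numerator has squared modulus at most $b^2\Ex_0[|g_2|^2|\mathcal X]$. The denominator is the density of the new measure on the $\sigma$-algebra generated by $\mathcal X$ and $w$, and is at least $1/2$. Hence the quotient has squared norm at most $2b^2\|g_2\|_2^2=2b^2(\|g\|_2^2-\|g_1\|_2^2)$.
\end{proof}

\begin{theorem}\label{hide}
If a chain satisfies $\|g_n\rho_n\|_{PM}\to0$, then
\[
\lim_{n\to\infty}\ \sup_{N\ge n}\|g_n\rho_N\|_{PM}=0 .
\]
\end{theorem}

\begin{proof}
Fix a free ultrafilter on $\mathbb N$. Limits in $l$, and the phrase ``almost all $l$'', refer to this ultrafilter.

Let $d\ge0$. Consider sequences $N_l\ge n_l\to\infty$, with $g_{n_l}$ defined, and $d$-tuples of characters $\chi^{(l)}:G\to S^d$. We usually suppress $l$. The images under $\chi$ of the measures $\rho_N\,dt$ and $g_n\rho_N\,dt$ have w*-limits $P$ and $Q$ on $S^d$, and $|Q|\le P$. Call $(P,Q)$ a \emph{limit pair of dimension $d$}, and put
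\[
W(P,Q)=\int\Big|\frac{dQ}{dP}\Big|^2dP\in[0,1].
\]
Let $V(d)$ be the supremum of $W$ over all limit pairs of dimension $d$. If the theorem failed, some limit pair of dimension one would have $Q\ne0$. So it is enough to prove that $V=0$.

For $m\in\Z^d$ write $\chi^m=\prod\chi_i^{m_i}$, and call $\int z^m\,dP$ and $\int z^m\,dQ$ the \emph{moments at $m$}. The image of a limit pair under $z\mapsto(z^{m_1},\dots,z^{m_r})$ is a limit pair of dimension $r$. If $P$ and $Q$ are invariant under the kernel of this homomorphism, then $dQ/dP$ factors through it, and the two pairs have the same value of $W$.

We claim that every limit pair of dimension $d$ satisfies either $Q=0$, or $d\ge1$ and one of
\begin{align}
W(P,Q)&\le V(d-1),\label{r1}\\
W(P,Q)&\le(1-\eta_k)V(d-1)+\eta_kV(d+k)\quad\text{for some }k\ge1,\label{r2}
\end{align}
where $\eta_k=2b_k^2=1/(2k+2)$.

\smallskip
\noindent\emph{Step 1. The last relevant index.} Call a Riesz index $j\in(n,N]$ \emph{$D$-visible} if $\chi^m\in\gamma_j\Lambda_j^D$ for some $m$ with $\|m\|_\infty\le D$. For fixed $D$ and large $l$ there are at most $d$ such indices. Indeed, suppose that $j_0<\dots<j_d$ are $D$-visible, with vectors $m_0,\dots,m_d$. There is a relation $\sum c_im_i=0$, in which the integers $c_i$ have no common factor and are bounded in terms of $d$ and $D$. Let $i$ be the largest index for which $c_i$ is admissible. Then $\prod_{r\le i}\chi^{c_rm_r}=1$, so that $\gamma_{j_i}^{c_i}\in\Lambda_{j_i}^{C}$ with $C$ depending only on $d$ and $D$. Since $j_i>n\to\infty$, this contradicts Definition \ref{chain}(a).

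Let $j(D)$ be the largest $D$-visible index, or $n$ if there is none. It is nondecreasing in $D$. By the preceding paragraph, the sequences $j(D)$ fall into at most $d+1$ classes modulo the ultrafilter. So there is $D_0$ such that, for each $D\ge D_0$, we have $j(D)=j(D_0)$ for almost all $l$. Put $j=j(D_0)$.

Let $\varphi$ be $1$ or $g_n$. At a Riesz index $i>n$, the spectrum of $\varphi(\rho_i-\rho_{i-1})$ lies in $\gamma_i^{\pm1}\Lambda_i^3$. Hence, for fixed $m$ and almost all $l$, the Riesz indices in $(j,N]$ contribute nothing to $\int\chi^m\varphi(\rho_N-\rho_j)$. The correction indices contribute at most $\sum_{i>n}\varepsilon_i$, which tends to zero. We may therefore replace $N$ by $j$ without changing $(P,Q)$.

If $j=n$ for almost all $l$, then $Q=0$ by hypothesis. This always happens when $d=0$, so $V(0)=0$. From now on we assume that $j>n$. There is then a fixed $m_0\in\Z^d$ such that, for almost all $l$,
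\[
\chi^{m_0}=\gamma_j\lambda,\qquad\lambda\in\Lambda_j^{D_0}.
\]

\smallskip
\noindent\emph{Step 2. A change of coordinates.} Call a sequence of characters \emph{old} if, for some fixed $D$, it lies in $\Lambda_j^D$ for almost all $l$. The old sequences form a group, and $\gamma_j^s$ is not old for any fixed admissible $s$. Thus
\[
L=\{m\in\Z^d:\chi^m\text{ is old}\}
\]
is a subgroup containing no admissible multiple of $m_0$. In case (I) it has rank at most $d-1$. In case (II) it contains $p\Z^d$, and $L/p\Z^d$ has dimension at most $d-1$. In either case there are $m_1,\dots,m_{d-1}\in L$ such that the characters $z^{m_i}$ of $S^d$ generate $\{z^m:m\in L\}$.

The spectra of $\rho_j$ and $g_n\rho_j$ lie in $\Lambda_j^3\cup\gamma_j^{\pm1}\Lambda_j^3$. So the moments of $P$ and $Q$ vanish outside $L+\Z m_0$, and both measures are invariant under the kernel of $z\mapsto(z^{m_1},\dots,z^{m_{d-1}},z^{m_0})$. Consequently $W(P,Q)$ can be computed from the tuple
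\begin{equation}\label{tuple}
(\chi^{m_1},\dots,\chi^{m_{d-1}},\gamma_j\lambda).
\end{equation}

Let $k$ and $u=h(\theta_1,\dots,\theta_k)$ be the data at the index $j$. If $k\to\infty$, then $\|\rho_j-\rho_{j-1}\|_1\le b_k\to0$. The moments then vanish outside $L$, so the last entry of \eqref{tuple} can be omitted, and \eqref{r1} holds.

\smallskip
\noindent\emph{Step 3. Removing the last factor.} In the remaining case $k$ is the same for almost all $l$, and the polynomials $h$ converge uniformly. We denote their limit again by $h$. Let $(P_0,Q_0)$ be the limit pair of dimension $d+k$ obtained from $\rho_{j-1}$, $g_n$ and the old characters
\[
(\chi^{m_1},\dots,\chi^{m_{d-1}};\ \lambda;\ \theta_1,\dots,\theta_k).
\]
Denote the three groups of coordinates by $x$, $y_0$ and $y$, and put $g=dQ_0/dP_0$.

Adjoin $\gamma_j$ as a further coordinate $v$. For $\rho_{j-1}$, all moments containing an admissible power of $v$ vanish in the limit, so we obtain the pair $(P_0\otimes dv,\,Q_0\otimes dv)$. For $\rho_j$ we obtain the same pair multiplied by $1+b_kh(y)\re v$. In terms of $w=y_0v$, this factor is
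\[
q=1+b_kh(y)\re(\bar y_0w).
\]
The tuple \eqref{tuple} corresponds to $(x,w)$. Hence $W(P,Q)=\|\Ex[g|x,w]\|_2^2$ for the measure $q\,dP_0\,dw$. By the definition of $V$,
\[
\|\Ex_0[g|x]\|_2^2\le V(d-1),\qquad\|g\|_2^2\le V(d+k).
\]
Lemma \ref{noise} now gives \eqref{r2}, and the claim is proved.

\smallskip
\noindent\emph{Step 4. A maximum principle.} Let $\varepsilon>0$. Since $V$ is bounded, $V(d)-\varepsilon d$ attains a maximum $M$, and $M\ge V(0)=0$. As $\eta_k(k+1)=1/2$, each alternative in the claim implies, for $d\ge1$, that
\[
W(P,Q)\le M+\varepsilon d-\varepsilon/2 .
\]
So the maximum is attained only at $d=0$, and $M=0$. Thus $V(d)\le\varepsilon d$ for every $\varepsilon>0$.
\end{proof}

\section{Construction of the set}

\begin{theorem}\label{set}
There are a compact set $E\subseteq G$ and a probability measure with support $E$, vanishing on all Helson sets, such that
\begin{equation}\label{root}
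\|u\|_{(E)}\le7\sqrt k\qquad(k\ge1,\ u\in\cG_k).
\end{equation}
\end{theorem}

\begin{proof}
Since $A(G)$ is separable, there is a sequence of pairs $(k_r,u_r)$, $r\ge1$, such that $\{u_r:k_r=k\}$ is a norm dense subset of $\cG_k$ for every $k$. Starting from $\rho_0=1$, we build a chain in rounds. Round $r$ starts at an index $n_r$, treats $u_r$, and produces a compact set $K_r$ and a polynomial $p_r$.

Suppose that the earlier rounds are complete, and write $n=n_r$, $k=k_r$, $u=u_r$. By Lemma \ref{flat}(i) there is a real polynomial $g_n$ with $|g_n|\le1$ and
\begin{equation}\label{gn}
\|g_n\rho_n\|_{PM}<2^{-r},\qquad\int(1-g_n^2)\rho_n<2^{-r}.
\end{equation}
Let $\mathcal T_r$ consist of $1$, the $g_{n_i}$ and $g_{n_i}^2$ with $i\le r$, and the $p_i$ with $i<r$. We include their spectra in every $\Lambda_j$ with $j>n$. Choose $\tau>0$ such that
\[
\tau\|\varphi\|\le2^{-r-3}\qquad(\varphi\in\mathcal T_r),
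\]
and let $\delta$ correspond to $\tau$ as in Proposition \ref{correct}.

Put $\kappa=\int_S(\re v)^2\,dv$, which is $1/2$ or $1$, and fix an integer $L>4/(\kappa^2b_k^2\delta)$. Let $n+1,\dots,n+L$ be Riesz indices, all with the function $u$. Characters $\gamma_j$ as in Definition \ref{chain} exist by \eqref{fresh}.

The functions $X_j=\re\gamma_j-\kappa b_ku$, $n<j\le n+L$, are bounded by $2$ and are orthogonal in $L^2(\rho_{n+L}\,dt)$. Indeed, for $i<j$, \eqref{keep} gives
\[
\int X_iX_j\rho_{n+L}=\int X_i\rho_{j-1}\,X_j(1+b_ku\re\gamma_j).
\]
By the choice of $\kappa$, the product $X_j(1+b_ku\re\gamma_j)$ is a linear combination of the functions $\gamma_j^s$, $u\gamma_j^s$, $u^2\gamma_j^s$, with $s$ admissible and $|s|\le2$. Since $\gamma_j^s\notin\Lambda_j^4$, the integral vanishes. It follows that
\[
e=u-\frac1{\kappa b_kL}\sum_{j=n+1}^{n+L}\re\gamma_j
\]
satisfies $\int e^2\rho_{n+L}<\delta$. Also $\|u-e\|\le4\sqrt{k+1}$.

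Apply Proposition \ref{correct} to $\rho_{n+L}$ and $e$, obtaining $\rho'$, $e'$ and an open set $U_r$. Put $n_{r+1}=n+L+1$ and $\rho_{n_{r+1}}=\rho'$. This is a correction index, with tolerance $2^{-r-3}$. On $U_r$, the function $u$ agrees with $u-e+e'$, and
\begin{equation}\label{local}
\|u-e+e'\|\le4\sqrt{k+1}+1\le7\sqrt k .
\end{equation}
Since $\int_{U_r}\rho'>1-\tau$, we can choose a compact set $K_r\subseteq U_r$ and a polynomial $p_r\ge0$ with $p_r\ge1$ outside $K_r$ and $\int p_r\rho'<2\tau$. This completes the round.

Let $\mu$ be a w*-cluster point of the measures $\rho_N\,dt$. By Theorem \ref{hide},
\begin{equation}\label{small}
\|g_{n_r}\mu\|_{PM}\to0.
\end{equation}
During round $i$, the integral of a member of $\mathcal T_i$ is unchanged at the Riesz indices, and changes by at most $2^{-i-3}$ at the correction index. Therefore \eqref{gn} gives
\begin{equation}\label{big}
\int(1-g_{n_r}^2)\,d\mu\to0 .
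\end{equation}
In the same way,
\[
\mu(G\setminus K_r)\le\int p_r\,d\mu\le3\cdot2^{-r-3}.
\]
Hence $K=\bigcap K_r$ has $\mu(K)\ge5/8$. Let $E$ be the support of $\mu|_K$. Every $U_r$ is a neighbourhood of $E$, so \eqref{root} follows from \eqref{local} and the density of the $u_r$.

Finally, let $F$ be a Helson set. For any polynomial $q$,
\[
\|1_Fg_{n_r}\mu\|_{PM}\le\|1_F-q\|_{L^1(\mu)}+\|q\|\,\|g_{n_r}\mu\|_{PM}.
\]
By \eqref{small}, the measures $1_Fg_{n_r}\mu$ tend to zero in $PM$ norm. By \eqref{big}, their total variations tend to $\mu(F)$. Thus $\mu(F)=0$, and the normalization of $\mu|_K$ is the required measure.
\end{proof}

\section{Operating functions and synthesis}

We deduce the properties of $E$ from \eqref{root} by sampling Fourier series. A real $f\in A(G)$ is the expectation of a random function $X=\re(c\chi)$ with $|c|=\|f\|$: choose $\chi$ with probability $|\hat f(\chi)|/\|f\|$, and give $c$ the argument of $\hat f(\chi)$. If $X_1,\dots,X_k$ are independent copies of $X$ and the polynomial $a$ is affine in each variable, then
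\begin{equation}\label{sample}
a(f,\dots,f)=\Ex\,a(X_1,\dots,X_k).
\end{equation}
This is an absolutely convergent convex combination in $A(G)$. The device is familiar from Maurey's empirical method, and its use with Bernstein polynomials below resembles that in \cite{np}.

Separating real and imaginary parts in \eqref{root}, we obtain
\begin{equation}\label{rootc}
\|h(\theta_1,\dots,\theta_k)\|_{(E)}\le14\sqrt k\,\|h\|_\infty
\end{equation}
for complex polynomials $h$ of degree at most $k^2$ in each variable.

\begin{proposition}\label{growth}
Let $E$ satisfy \eqref{root}, and let $f\in A(G)$ be real.

\textbf{(i)} $\|e^{if}\|_{(E)}\le400\,(\|f\|+2)$.

\textbf{(ii)} $\|e^{itf}\|_{(E)}=o(|t|)$ as $t\to\pm\infty$.

\textbf{(iii)} If $\Phi:\R\to\mathbb C$ has a locally H\"older continuous derivative, then $\Phi\circ f|_E\in A(E)$.
\end{proposition}

\begin{proof}
Suppose that $k\ge4$ and $f=f_0+f_1$, where $f_0$ is a real polynomial with at most $k$ terms, $\|f_0\|\le k$ and $\|f_1\|^2\le k$. We claim that
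\begin{equation}\label{split}
\|e^{if}\|_{(E)}\le400\sqrt k .
\end{equation}
Sampling $f_1$, we have
\[
Y:=\Big(1+\frac{if_0}{k^2}\Big)^{k^2}\Big(1+\frac{if_1}k\Big)^k
=\Ex\,\Big(1+\frac{if_0}{k^2}\Big)^{k^2}\prod_{r=1}^k\Big(1+\frac{iX_r}k\Big).
\]
Write $f_0=\sum_{r\le k}\re(c_r\theta_r)$ with $\sum|c_r|\le k$. Each function under the expectation is then a polynomial in $2k$ characters, of degree at most $k^2$ in each. On $\T^{2k}$ this polynomial is bounded by $(1+k^{-2})^{k^2/2}(1+k^{-1})^{k/2}\le e$. By \eqref{rootc}, $\|Y\|_{(E)}\le14e\sqrt{2k}$.

The function $\ell(x)=x-\log(1+x)$ satisfies $\|\ell(x)\|\le\|x\|^2$ for $\|x\|\le1/2$, and
\[
e^{if}=Y\exp\big(k^2\ell(if_0/k^2)+k\,\ell(if_1/k)\big).
\]
The exponent has norm at most $2$. Since $14\sqrt2\,e^3<400$, \eqref{split} follows.

(i) Take $f_0=0$ and $k=\max(4,\lceil\|f\|^2\rceil)$.

(ii) Given $\varepsilon>0$, write $f=f_0+f_1$ with $f_0$ a real polynomial and $\|f_1\|\le\varepsilon$. For large $|t|$, \eqref{split} applies to $tf_0+tf_1$ with $k=\lceil\varepsilon^2t^2\rceil$. Hence $\limsup\|e^{itf}\|_{(E)}/|t|\le400\varepsilon$.

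(iii) After rescaling, $\|f\|\le1$. Suppose that $|\Phi'(x)-\Phi'(y)|\le M|x-y|^\alpha$ on $[-1,1]$, where $0<\alpha\le1$. Let $B_k(x)$ be the expected value of $\Phi$ at the average of $k$ independent signs of mean $x$. These Bernstein polynomials converge to $\Phi$ on $[-1,1]$.

For $s\in\{\pm1\}^{2k}$, let $\bar s$ be the average of the entries of $s$, and $\bar s_T$ their average over a uniformly chosen $k$-element set $T$. The variable $\bar s_T$ has mean $\bar s$ and variance at most $1/k$. By Taylor's formula,
\[
a(s):=\Phi(\bar s)-\Ex_T\Phi(\bar s_T)\quad\text{satisfies}\quad|a(s)|\le Mk^{-(1+\alpha)/2}.
\]
The extension of $a$ which is affine in each variable obeys the same bound on $[-1,1]^{2k}$, and $a(x,\dots,x)=B_{2k}(x)-B_k(x)$. By \eqref{sample} and \eqref{rootc},
\[
\|B_{2k}(f)-B_k(f)\|_{(E)}\le14\sqrt2\,Mk^{-\alpha/2}.
\]
So $B_{2^r}(f)|_E$ converges in $A(E)$, and its limit is $\Phi\circ f|_E$.
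\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Every non-discrete locally compact abelian group contains a nonempty compact set $E$ with the following properties.

\textbf{(a)} $E$ is the support of a probability measure which vanishes on all Helson sets. In particular, no nonempty relatively open subset of $E$ is covered by countably many Helson sets.

\textbf{(b)} There is a constant $C$ such that $R\le N_E(R)\le C(1+R)$ for all $R>0$.

\textbf{(c)} Every function with a locally H\"older continuous derivative operates on $A(E)$.

\textbf{(d)} Every closed subset of $E$ satisfies spectral synthesis.
\end{theorem}

\begin{proof}
First let $G$ be of kind (I) or (II), and take $E$ from Theorem \ref{set}. Then (a) holds. Real elements of $A(E)$ have real extensions of almost the same norm, so (b) and (c) follow from Lemma \ref{lower} and Proposition \ref{growth}.

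For (d) we use the Gelfand--Hille theorem \cite{h}: an element $x$ of a unital Banach algebra, with spectrum $\{1\}$ and $\|x^n\|=o(|n|)$ as $n\to\pm\infty$, is the identity. Let $F\subseteq E$ be closed and nonempty, and let $f\in I(F)$ be real. The maximal ideal space of $A(G)/J(F)$ is $F$, so the image of $e^{itf}$ in this algebra has spectrum $\{1\}$. Since $J(E)\subseteq J(F)$, Proposition \ref{growth}(ii) shows that this image equals $1$ for every real $t$. Differentiating at $t=0$ gives $f\in J(F)$. As $I(F)$ is spanned by its real elements, $I(F)=J(F)$.

Now let $G$ be any non-discrete locally compact abelian group. By the structure theorem, it has a closed subgroup which is either $\R$ or infinite and compact. In the second case it has a closed subgroup of kind (I) or (II). Indeed, every infinite abelian group has a countably infinite quotient, and an infinite abelian group of bounded exponent has $\bigoplus_{\mathbb N}\Z/p\Z$ as a quotient for some $p$.

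Passing from a closed subgroup to $G$ changes neither the restriction algebra of a compact set nor, by Reiter's injection theorem \cite{rs}, whether the set satisfies synthesis. It remains to treat $\R$. Restrict the measure obtained on $\T$ to a short closed arc of positive measure, normalize it, and take its support. Properties (a)--(d) persist, and they transfer to $\R$ because $A(\T)$ and $A(\R)$ are locally isomorphic \cite{ru}.
\end{proof}

We finish by returning to masa-bimodules. Let $G$ be an infinite compact metrizable abelian group. Let $\mathcal D$ be the multiplication masa of $L^2(G)$, write $M_\chi$ for multiplication by $\chi$, and $\lambda_t$ for translation by $t$. Each space $\mathcal D\lambda_t$ is a normalizing masa-bimodule in the sense of \cite{kt}. The convolution operators, that is, the operators commuting with all $\lambda_t$, form the dual of $A(G)$. Such an operator is \emph{supported} in a closed set $F$ if it annihilates $J(F)$. The proof below is the usual transference argument; compare \cite{fr}.

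\begin{corollary}
Let $E\subseteq G$ be as in Theorem \ref{main}, and let $\mathcal U$ be the w*-closed $\mathcal D$-bimodule generated by any family of convolution operators supported in $E$. Then $\mathcal U$ is reflexive, and it is the w*-closed span of the spaces $\mathcal D\lambda_t$, $t\in F$, for some closed set $F\subseteq E$.
\end{corollary}

\begin{proof}
Let $\mathcal X$ be the w*-closed span of the operators $M_\chi TM_\chi^*$, with $T$ in the family and $\chi\in\Gamma$. Its preannihilator is a closed ideal of $A(G)$ containing $J(E)$. By Theorem \ref{main}(d), this ideal is $I(F)$ for some closed $F\subseteq E$. So $\mathcal X$ is the w*-closed span of $\{\lambda_t:t\in F\}$, which gives the second assertion.

Let $\mathcal M$ be the space of operators $T$ with $1_\beta T1_\alpha=0$ for all Borel sets $\alpha,\beta$ such that $(\beta-\alpha)\cap F=\emptyset$. It is a reflexive masa-bimodule containing $\mathcal U$, and it is invariant under conjugation by translations. For $T\in\mathcal M$ put $T_\chi=\int\overline{\chi(s)}\,\lambda_sT\lambda_s^*\,ds$. Then $M_\chi T_\chi$ is a convolution operator in $\mathcal M$. It is therefore supported in $F$, and so belongs to $\mathcal X$. By Fej\'er summation, $T$ lies in the w*-closed span of the $T_\chi$. Hence $\mathcal M=\mathcal U$.
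\end{proof}

\noindent\textbf{Remarks (i)} The dichotomy problem is also posed for subsets of discrete groups, with Sidon sets in place of Helson sets. Our construction needs characters tending to infinity in the dual group, and it does not settle that version.

\noindent\textbf{(ii)} We do not know whether all Lipschitz functions can operate on the restriction algebra of a non-Helson set. The series in the proof of Proposition \ref{growth}(iii) diverges at this endpoint.

\end{document}
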